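\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sK}{\mathsf K}
\newcommand{\sk}{\mathsf k}
\newcommand{\sC}{\mathsf C}
\newcommand{\fn}{\mathfrak n}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[The super Efimov law]{The Double Exponential Law for the Negative Eigenvalues of Three Resonant Particles in the Plane}
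\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic behavior of the individual negative eigenvalues of three identical fermions in the plane whose short range pair potential has a $p$-wave resonance. We prove that $E_n\sim -C\exp(-2e^{3\pi n/4+\theta})$, which is the super Efimov law predicted by Nishida, Moroz and Son, and we compute $C$ from the two-body problem. We also prove the corresponding law for every mass ratio, and show that an anisotropic resonance produces a different universal exponent.
\end{abstract}

\maketitle

\section{Introduction}

Consider three quantum particles with short range pair forces, and suppose that the pairs have no bound states but are on the verge of binding. The three-body Hamiltonian $H$ may then have infinitely many negative eigenvalues. The first question is how fast the number $N_E(H)$ of eigenvalues below $-E$, counted with multiplicity, grows as $E\downarrow0$. The finer question, which is our subject, is where each eigenvalue lies.

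For particles in $\R^3$ this accumulation was discovered by Efimov \cite{Ef} and proved by Yafaev \cite{Ya}. Sobolev \cite{So} and Tamura \cite{Ta} showed that $N_E(H)$ is asymptotic to a multiple of $\log E^{-1}$. See \cite{BFT,FFT} for the individual levels of zero range models, and \cite{RSc} for a four-body effect in the plane.

Three particles in the plane behave differently. In 2013 Nishida, Moroz and Son \cite{NMS} predicted that identical fermions at a $p$-wave resonance have two towers of bound states, with angular momenta $\pm1$ and energies
\begin{equation}\label{NMS}
E_n\propto \exp\bigl(-2e^{3\pi n/4+\theta}\bigr),
\end{equation}
where $\theta$ depends on the potential. They called this the super Efimov effect, and Moroz and Nishida \cite{MN} extended the prediction to unequal masses. Adiabatic approximations lead instead to effective potentials of size $\rho^{-2}(\log\rho)^{-1}$, which would give a much denser spectrum, see \cite{VFJZ} and the discussions in \cite{GWY,MN}. The closest rigorous result is due to Gridnev \cite{Gr}. For identical fermions and a class of radial potentials he proved that $N_E(H)\sim\frac{8}{3\pi}\log\log E^{-1}$, which determines $\log\log|E_n|^{-1}$ up to $o(n)$. We will determine $E_n$ itself up to a factor $1+o(1)$. To our knowledge neither the existence of $\theta$, nor the convergence of $\log|E_{n+1}|/\log|E_n|$, nor the effect for unequal masses has been proved before.

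In Jacobi coordinates $(x,y)\in\R^2\times\R^2$ the kinetic energy is $H_0=-\Delta_x-\Delta_y$. For $0<c<1$ and $s=\sqrt{1-c^2}$, set
\[
S\Psi(x,y)=\Psi(cx+sy,\,sx-cy),\qquad S'\Psi(x,y)=\Psi(-x,y),\qquad P=\tfrac12(1-S').
\]
We treat two systems, and attach a number $\nu$ to each.

\smallskip
\noindent\emph{Three identical fermions.} Here $c=\frac12$, $\nu=-2$, and
\begin{equation}\label{Hf}
\begin{gathered}
H=H_0+V(x)+V\bigl(\tfrac12x+\tfrac{\sqrt3}2y\bigr)+V\bigl(\tfrac12x-\tfrac{\sqrt3}2y\bigr)\\
\text{on }\ \cH=\{\Psi\in L^2(\R^4):S\Psi=S'\Psi=-\Psi\}.
\end{gathered}
\end{equation}

\noindent\emph{Mixtures.} Two identical bosons ($\nu=1$) or fermions ($\nu=-1$) of mass $u$ interact in the odd partial waves with a particle of mass $1$. Here $c=u/(1+u)$ and
\begin{equation}\label{Hm}
H=H_0+V(x)P+S\,V(x)P\,S\quad\text{on }\ \cH=\{\Psi\in L^2(\R^4):S\Psi=\nu\Psi\}.
\end{equation}
The projection $P$ excludes $s$-wave binding of the pairs, as the Pauli principle does in \eqref{Hf}.

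\smallskip
We always assume that $V$ is real and even, that
\begin{equation}\label{hyp}
|V(x)|\le C(1+|x|)^{-b}\ \text{ for some } b>4,\qquad -\Delta+V\ge0\ \text{ on odd functions.}
\end{equation}
Let $\cR$ be the space of odd solutions of $(-\Delta+V)\varphi=0$ with $\nabla\varphi\in L^2(\R^2)$, and let $m=\dim\cR$. We consider two kinds of resonance:
\begin{itemize}
\item[(R)] $V$ is radial and $\cR\ne\{0\}$;
\item[(A)] $m=1$ and $\cR\not\subset L^2(\R^2)$.
\end{itemize}
We will see in Lemma \ref{res} that $m=2$ in case (R), and that in both cases, after a rotation, $\cR$ has a real basis whose unitary Fourier transforms satisfy
\begin{equation}\label{basis}
\hat\varphi_j(k)=-ik_j|k|^{-2}+O(|k|)\quad\text{as }k\to0,\qquad 1\le j\le m.
\end{equation}
We define a two-body momentum scale $\Lambda>0$, an inverse effective range, by
\begin{equation}\label{Lam}
\frac1\pi\int_{|k|>\mu}|\hat\varphi_1(k)|^2\,dk=\log\frac\Lambda\mu+o(1)\quad\text{as }\mu\to0.
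\end{equation}
Let $E_1<E_2<\dots$ denote the distinct negative eigenvalues of $H$.

\begin{theorem}\label{T1}
Let $H$ be given by \eqref{Hf}, and assume \eqref{hyp} and {\rm(R)}. The negative spectrum of $H$ is discrete and infinite, and there is $\theta\in\R$ such that
\begin{equation}\label{law}
E_n=-\Lambda^2\exp\bigl(-2e^{\pi n/\gamma+\theta}-2d\bigr)\bigl(1+O(e^{-\pi n/(2\gamma)})\bigr)\quad\text{as }n\to\infty,
\end{equation}
where
\[
\gamma=\frac43,\qquad d=\frac{530\log(4/3)-112}{73}.
\]
For large $n$ the eigenspace of $E_n$ has dimension two and carries the angular momenta $\pm1$.
\end{theorem}

This proves \eqref{NMS} and identifies the constant of proportionality. For the general case we set
\begin{equation}\label{Is}
I_1=\frac{\log s}{c},\qquad I_3=\frac1c+\frac{2-c^2}{c^3}\log s,\qquad
I_*=\begin{cases}I_3&\text{if }m=2,\\ \frac12(I_1+I_3)&\text{if }m=1,\end{cases}
\end{equation}
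and
\begin{equation}\label{gd}
\gamma=\sqrt{\frac m2}\,\frac{|\nu|c}{s^2},\qquad
d=\frac{\gamma^2+\nu(1+2\gamma^2)I_1+2\nu\gamma^2I_*}{1+4\gamma^2}.
\end{equation}
For $c=\frac12$, $\nu=-2$ and $m=2$ these are the constants of Theorem \ref{T1}.

\begin{theorem}\label{T2}
Let $H$ be given by \eqref{Hm}, with any $u>0$ and either statistics, and assume \eqref{hyp} and {\rm(R)}. Then the conclusions of Theorem \ref{T1} hold with the constants \eqref{gd}. In particular $\gamma=u(1+u)/(1+2u)$.
\end{theorem}

This is the exponent predicted in \cite{MN}. When an anisotropy leaves only one resonant direction, the effect persists but the exponent changes.

\begin{theorem}\label{T3}
Let $H$ be given by \eqref{Hf} or \eqref{Hm}, and assume \eqref{hyp} and {\rm(A)}. The negative spectrum of $H$ is discrete and infinite, $E_n$ is simple for large $n$, and \eqref{law} holds for some $\theta\in\R$ with the constants \eqref{gd}. For three identical fermions $\gamma=2\sqrt2/3$.
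\end{theorem}

The following is immediate from \eqref{law}.

\begin{corollary}
Under the hypotheses of any of these theorems,
\[
\lim_{n\to\infty}\frac{\log|E_{n+1}|}{\log|E_n|}=e^{\pi/\gamma},\qquad
N_E(H)=\frac{m\gamma}{\pi}\log\log E^{-1}+O(1)\quad\text{as }E\downarrow0.
\]
\end{corollary}

The number $\theta$ is the asymptotic phase of a three-body solution at zero energy, and our method gives no formula for it. We do not treat non-radial potentials with $m\ge2$, or pairs with an odd $L^2$ eigenfunction at zero energy.

\subsection{The Strategy of the Proofs}
We take our plan from the work of S\'a Barreto and Wang \cite{SW} on asymptotically hyperbolic manifolds, which has Euclidean predecessors in \cite{HM,KS}. They remove a compact region by bracketing, at the cost of boundedly many eigenvalues. They then separate variables on the end, and count zeros by Sturm's theorem and a Pr\"ufer angle in an iterated logarithmic variable. The second member of their hierarchy of critical operators \cite[Theorem 1.4]{SW} is
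\begin{equation}\label{SWmodel}
-\frac{d^2}{d\rho^2}-\frac1{4\rho^2}-\frac{\frac14+\gamma^2}{\rho^2(\log\rho)^2},
\end{equation}
whose zero energy solutions have the phase $\gamma\log\log\rho$.

We carry out this plan in the momentum $p$ dual to $y$, with a small disc about $p=0$ as the end. Section \ref{sBS} reduces $H$ to an operator in this variable, as in \cite{Gr,So,Ya}. In Section \ref{sBr} we bound that operator by $m$ copies of \eqref{SWmodel}, which gives an upper bound for $N_E(H)$ with bounded remainder. In Section \ref{sAs} we construct an exact zero energy solution and locate its zeros with the Pr\"ufer angle. The leading part of the equation it solves, a coupling of an $s$-wave to a $d$-wave, was found in \cite{NMS}. Each zero yields a quasimode, and hence an eigenvalue of the form \eqref{law}. The upper bound leaves room for only finitely many other eigenvalues.

\section{The Birman--Schwinger Operator of $H$}\label{sBS}

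We write $A[\xi]=(\xi,A\xi)$, and denote by $\av{f}$ the mean of $f$ over circles centered at the origin. We regard $\C^m$ as the span of the first $m$ coordinate vectors $\mathbf e_j$ of $\C^2$.

\subsection{The Two-Body Operator}
Let $\cK$ be the space of odd functions in $L^2(\R^2)$ and let $v=|V|^{1/2}$. Let $J=1$ where $V\ge0$ and $J=-1$ elsewhere. Define $Z(k):\cK\to\C$ by
\[
Z(k)\xi=i\,\widehat{v\xi}(k)=\frac1{2\pi}\int\sin(k\cdot x)\,v(x)\xi(x)\,dx.
\]
Fix $\delta\in(0,1)$ with $2\delta<b-4$. Then $(1+|x|)^{1+\delta}v\in L^2$, and therefore
\begin{equation}\label{Z}
\|Z(k)\|\le C\min(|k|,1),\qquad \|\nabla Z(k)\|\le C,\qquad \|\nabla Z(k)-\nabla Z(k')\|\le C|k-k'|^\delta.
\end{equation}
For $\mu>0$ let $M(\mu)=J+v(-\Delta+\mu^2)^{-1}v$, acting on $\cK$. The operator $M(\mu)-J$ is compact and non-negative, and
\begin{equation}\label{Mdiff}
M(\mu')-M(\mu)=\int\frac{(\mu^2-\mu'^2)\,Z(k)^*Z(k)}{(|k|^2+\mu^2)(|k|^2+\mu'^2)}\,dk.
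\end{equation}
So $M(\mu)$ is non-increasing in $\mu$, and by \eqref{Z} it has a norm limit $M(0)$, which is a Fredholm operator.

\begin{lemma}\label{res}
In case {\rm(R)} we have $m=2$. In both cases $\cR$ has, after a rotation, a real basis satisfying \eqref{basis}. The map $\cE a=-\sqrt2\,Jv\sum_j a_j\varphi_j$ is an isomorphism from $\C^m$ onto $\ker M(0)$, and
\begin{equation}\label{ZE}
Z(k)\cE a=\sqrt2\,k\cdot a+O(|k|^3|a|).
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in\cK$ define $f_\xi$ by $\hat f_\xi=|k|^{-2}\widehat{v\xi}$. By \eqref{Z} we have $\hat f_\xi\in L^1$ and $\nabla f_\xi\in L^2$, and
\begin{equation}\label{fxi}
-\Delta f_\xi=v\xi,\qquad vf_\xi=(M(0)-J)\xi.
\end{equation}
If $M(0)\xi=0$, then $\xi=-Jvf_\xi$ and $f_\xi\in\cR$. Conversely, let $\varphi\in\cR$. Hardy's inequality for odd functions shows that $\xi=-Jv\varphi\in\cK$. The function $\varphi-f_\xi$ is odd and harmonic with gradient in $L^2$, so it vanishes, and $M(0)\xi=0$.

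In particular $\varphi$ is bounded. Splitting the following integral at $|x'|=|x|/2$, we find
\[
\varphi(x)=\frac1{4\pi}\int\log\frac{|x-x'|}{|x+x'|}\,V(x')\varphi(x')\,dx'=O(|x|^{-1}).
\]
Hence $|x|^3V\varphi\in L^1$, and $|k|^2\hat\varphi(k)=-ik\cdot w+O(|k|^3)$ for some vector $w$, which vanishes exactly when $\varphi\in L^2$. In case (A) we choose $\varphi$ real, and rotate and normalize so that $w=\mathbf e_1$.

In case (R) each angular component of $\varphi$ lies in $\cR$ and annuls the form of $-\Delta+V$. In angular momentum $j$ this form exceeds the non-negative form in angular momentum $1$ by $(j^2-1)\int|\varphi|^2|x|^{-2}$, so only $j=\pm1$ occur. The radial equation has a one dimensional space of solutions regular at the origin, and thus $m=2$. It also has a basis of solutions asymptotic to $|x|^{\pm1}$ at infinity, so no non-zero element of $\cR$ is in $L^2$. This gives \eqref{basis}, and \eqref{ZE} follows because $v\cE a=-\sqrt2\,\Delta\sum_j a_j\varphi_j$.
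\end{proof}

\begin{lemma}\label{Mexp}
For $\mu>0$ the operator $M(\mu)$ is invertible, and $M(\mu)^{-1}$ is bounded on every half-line $[\mu_0,\infty)$ with $\mu_0>0$. With $\ell=\log(\Lambda/\mu)$ we have, as $\mu\to0$,
\begin{gather}
\|M(\mu)-M(0)\|=O(\mu^2\ell),\qquad \cE^*M(\mu)\cE=-2\pi\mu^2\ell+O(\mu^4\ell),\label{M1}\\
M(\mu)^{-1}=-\frac{\cE\cE^*}{2\pi\mu^2\ell}+O(1).\label{M2}
\end{gather}
\end{lemma}

\begin{proof}
A vector in $\ker M(\mu)$ would give an odd eigenfunction of $-\Delta+V$ with eigenvalue $-\mu^2$, contrary to \eqref{hyp}. Since $M(\mu)$ is Fredholm, continuous, and tends to $J$ as $\mu\to\infty$, the first assertion follows.

The first estimate in \eqref{M1} comes from \eqref{Z} and \eqref{Mdiff}. The matrix $\cE^*M(\mu)\cE$ is scalar, by $O(2)$ symmetry if $m=2$, and it equals
\[
-2\mu^2\int|\hat\varphi_1(k)|^2\frac{|k|^2}{|k|^2+\mu^2}\,dk.
\]
Write $|\hat\varphi_1|^2=k_1^2|k|^{-4}1_{|k|<\Lambda}+f$. By \eqref{basis} and \eqref{Lam}, $f$ is bounded and integrable with $\int f=0$. The two terms contribute $\frac\pi2\log(1+\Lambda^2/\mu^2)$ and $O(\mu^2\ell)$ to the integral, which proves \eqref{M1}.

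Finally, decompose $\cK=\cE\C^m\oplus(\ker M(0))^\perp$. The second diagonal block of $M(\mu)$ has a uniformly bounded inverse for small $\mu$, and the off-diagonal blocks are $O(\mu^2\ell)$. The Schur complement on $\C^m$ is therefore $-2\pi\mu^2\ell+O(\mu^4\ell^2)$, and block inversion gives \eqref{M2}.
\end{proof}

\subsection{The Exchange Operator}
Let $\Pi$ be the orthogonal projection onto $\cH$. Let $\fn=3$ for \eqref{Hf} and $\fn=2$ for \eqref{Hm}. In the first case $6\Pi=1-S-S'-S'SS'+SS'+S'S$, and in the second $2\Pi=1+\nu S$. In both cases
\begin{equation}\label{Pi}
H=H_0+\fn\,\Pi VP\ \text{ on }\cH,\qquad \fn\,P\Pi P=P+\nu PSP.
\end{equation}
The Fourier transform in $y$ identifies $PL^2(\R^4)$ with $\cX=L^2(\R^2_p;\cK)$. For $\kappa>0$ we set
\[
G=(H_0+\kappa^2)^{-1},\qquad \mu=\mu(p)=\sqrt{|p|^2+\kappa^2},\qquad L=\log(\Lambda/\kappa),
\]
and we define on $\cX$
\[
A(\kappa)=J+\fn\,vP\Pi Gv=M(\mu)+\nu K_\kappa,\qquad K_\kappa=vPSGv.
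\]
The change of variables $q=sk-cp$ shows that $K_\kappa$ has the kernel
\begin{equation}\label{K}
K_\kappa(p,q)=\frac{Z\bigl(\frac{q+cp}{s}\bigr)^*Z\bigl(\frac{p+cq}{s}\bigr)}{D+s^2\kappa^2},\qquad D=|p|^2+|q|^2+2c\,p\cdot q.
\end{equation}
We use this formula for $\kappa=0$ as well. The kernel is real, and $K_\kappa(-p,-q)=K_\kappa(p,q)=K_\kappa(q,p)^*$. Put $\varrho=|p|+|q|$, so that $D$ is comparable to $\varrho^2$. Schur's test with the function $|q|^{-1}$ shows that
\begin{equation}\label{schur}
\text{the kernel }\varrho^{-2}\text{ defines a bounded operator on }L^2(\R^2).
\end{equation}

\begin{lemma}\label{Kest}
The operators $K_\kappa$, $\kappa\ge0$, are compact, and $\|K_\kappa-K_0\|\le C\kappa^2$. Uniformly in $\kappa$,
\begin{gather}
\|K_\kappa(p,q)\|\le \frac C{(1+\varrho)^2},\qquad
\|K_\kappa(p,q)-K_\kappa(p,0)\|\le\frac{C|q|}{\varrho\,(1+|p|)},\label{K1}\\
\|K_\kappa(\cdot,q)-K_\kappa(\cdot,0)\|_{L^2}\le C|q|^{1/2}\quad\text{for }|q|\le1,\label{K2}\\
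\|K_0(\cdot,q)+K_0(\cdot,-q)-2K_0(\cdot,0)\|_{L^2}\le C|q|.\label{K3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{Z} the first bound in \eqref{K1} holds, and $\|\nabla_qK_\kappa\|\le C\varrho^{-1}(1+\varrho)^{-1}$. These give the second bound for $|q|>|p|$ and for $|q|\le|p|$ respectively, and \eqref{K2} follows by integration.

On the disc $|q|\le|p|$, the $\delta$-H\"older seminorm of $\nabla_qK_0(p,\cdot)$ is $O(|p|^{-1-\delta})$, again by \eqref{Z}. So the function in \eqref{K3} is bounded by $C\min(1,|q|/|p|)^{1+\delta}$, whose $L^2$ norm is $C|q|$.

Since $\|K_\kappa(p,q)-K_0(p,q)\|\le C\kappa^2\varrho^{-2}$, the bound on $K_\kappa-K_0$ follows from \eqref{schur}. For $\kappa>0$, cutting $G$ off to $|k|^2+|p|^2\le R^2$ changes $K_\kappa$ by $O(R^{-2})$ in norm and leaves a Hilbert--Schmidt operator. Hence $K_\kappa$ is compact, and so is its limit $K_0$.
\end{proof}

We will need the $m\times m$ matrices $\sK_\kappa(p,q)=\cE^*K_\kappa(p,q)\cE$. Let $\sK^\circ$ and $\Omega$ be the upper left $m\times m$ blocks of
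\begin{equation}\label{Kh}
\frac{2\,(q+cp)(p+cq)^{\mathsf T}}{s^2D}\qquad\text{and}\qquad\frac{2\,pp^{\mathsf T}}{|p|^2}-1
\end{equation}
respectively. By \eqref{ZE}, for $\varrho\le2$,
\begin{equation}\label{Kapp}
\sK_0=\sK^\circ+O(\varrho^2),\qquad
\sK_\kappa(p,0)=\frac c{s^2}\,\lambda(|p|)\,(1+\Omega)+O(|p|^2),\qquad\lambda(r)=\frac{r^2}{r^2+s^2\kappa^2}.
\end{equation}
We set
\begin{equation}\label{Om}
\beta=\sqrt{m/2},\quad g=\nu c/s^2,\quad\gamma_*=\beta g,\qquad\text{so that}\qquad
\av{\Omega}=0,\quad\av{\Omega^2}=\beta^2,\quad\gamma=|\gamma_*|.
\end{equation}

\section{Bracketing}\label{sBr}

In this section $N_E(H)$ stands for the dimension of the spectral subspace of $H$ for $(-\infty,-E)$. The next result shows in particular that the negative spectrum is discrete.

\begin{prop}\label{upper}
There is a constant $C$ such that $N_{\kappa^2}(H)\le\frac{m\gamma}\pi\log L+C$ for all small $\kappa>0$.
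\end{prop}

We first deal with the fact that $V$ may change sign. Let $\cK_+=\ker(J-1)\subset\cK$, and let
\[
\cL_0=\{\xi\in\cK:M(0)\xi\perp\cK_+\},\qquad\cL=L^2(\R^2;\cL_0).
\]
The compression of $M(0)$ to $\cK_+$ is at least $1$, so $\cK$ is the topological direct sum of $\cL_0$ and $\cK_+$.

\begin{lemma}\label{sign}
There is $c_0>0$ such that $-M(0)[\xi]\ge c_0\operatorname{dist}(\xi,\ker M(0))^2$ for $\xi\in\cL_0$. Moreover, $N_{\kappa^2}(H)$ is at most the supremum of the dimensions of the subspaces of $\cL$ on which $A(\kappa)$ is positive definite.
\end{lemma}

\begin{proof}
If $\xi\in\cL_0$, then $JM(0)\xi=-M(0)\xi$. By \eqref{hyp} and \eqref{fxi},
\[
0\le\|\nabla f_\xi\|^2+J[vf_\xi]=(M(0)-J)[\xi]+J[(M(0)-J)\xi]=-M(0)[\xi]-\|M(0)\xi\|^2.
\]
Since $M(0)$ is Fredholm, the first claim follows.

Let $W=\sqrt\fn\,G^{1/2}\Pi v:\cX\to\cH$. Then $A(\kappa)=J+W^*W$ and $G^{1/2}(H+\kappa^2)G^{1/2}=1+WJW^*$. Expanding the squares, we get for $f\in\cH$ and $\xi\in\cX$
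\[
A(\kappa)[\xi]=\|f+W\xi\|^2-(1+WJW^*)[f]+J[\xi-JW^*f].
\]
Let $\xi$ be the component of $JW^*f$ in $\cL$ along $L^2(\R^2;\cK_+)$. Then the last term is non-negative. So $f\mapsto\xi$ maps any subspace on which $1+WJW^*$ is negative definite injectively onto one on which $A(\kappa)$ is positive definite.
\end{proof}

\subsection{The Model Operator on the End}
Let $0<\kappa<\mu_0<1$. The end is the disc $X_\infty=\{p:\mu(p)<\mu_0\}$. For $a\in L^2(X_\infty;\C^m)$, extended by zero, we set
\[
\|a\|_*=\|\mu a\|_{L^2},\qquad\Theta(r)=\int_{|q|<r}a(q)\,dq.
\]

\begin{lemma}\label{exch}
There is $C$, independent of $\mu_0$ and $\kappa$, such that if $\int a=0$, then
\[
|\nu K_\kappa[\cE a]|\le 2|g|\int|a-\av a|\,|\Omega\,\Theta(|p|)|\,dp+C\|a\|_*^2.
\]
\end{lemma}

\begin{proof}
We apply the Cauchy--Schwarz inequality on $|q|<r$ and, using $\int a=0$, on $r<|q|<1$. This gives
\begin{equation}\label{Th}
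|\Theta(r)|^2\le \pi\|a\|_*^2\,\min\bigl\{\log(1+r^2/\kappa^2),\ 2\log(1/r)\bigr\},\qquad r<1.
\end{equation}
By the symmetry of the kernel,
\[
K_\kappa[\cE a]=2\re\iint_{|q|<|p|}\overline{a(p)}\cdot\sK_\kappa(p,q)a(q)\,dq\,dp.
\]
Replacing $\sK_\kappa(p,q)$ by $\sK_\kappa(p,0)$ changes the integrand by at most $C\varrho^{-2}|\mu a|(p)\,|\mu a|(q)$, by \eqref{K1}. By \eqref{schur} the total change is $O(\|a\|_*^2)$. The term $O(|p|^2)$ in \eqref{Kapp} also contributes $O(\|a\|_*^2)$, by the second bound in \eqref{Th}. What remains is $c/s^2$ times
\[
2\re\int\lambda\,\bar a\cdot\Theta\,dp+2\re\int\lambda\,\bar a\cdot\Omega\Theta\,dp.
\]
Since $\Theta'=2\pi r\av a$ and $\Theta(0)=\Theta(1)=0$, the first term is
\[
\int_0^1\lambda\,(|\Theta|^2)'\,dr=-\int_0^1\lambda'\,|\Theta|^2\,dr.
\]
This is $O(\|a\|_*^2)$ by \eqref{Th}, because $\int_0^\infty\lambda'(r)\log(1+r^2/\kappa^2)\,dr$ is finite and independent of $\kappa$. In the second term $0\le\lambda\le1$, and we may subtract $\av a$ from $a$ since $\av\Omega=0$.
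\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Write $\xi\in\cL$ as $\xi=\cE a+\eta$, where $\eta(p)\perp\ker M(0)$ on $X_\infty$ and $a=0$ outside $X_\infty$. Let $\ell=\log(\Lambda/\mu)$. If $\mu_0$ is small, Lemma \ref{sign} and \eqref{M1} give, for $\mu\le\mu_0$,
\[
-M(\mu)[\xi]\ge\frac{c_0}2\|\eta\|^2+(2\pi\mu^2\ell-C\mu^4\ell^2)|a|^2\ge\frac{c_0}2\|\eta\|^2+2\pi\mu^2(\ell-1)|a|^2.
\]
In particular $-M(\mu_0)$ is coercive on $\cL_0$, and we have $-M(\mu)\ge-M(\mu_0)$ for $\mu\ge\mu_0$. So there is $\epsilon\in(0,1)$, depending on $\mu_0$ but not on $\kappa$, with
\begin{equation}\label{diag}
-\int M(\mu)[\xi(p)]\,dp\ge 4\epsilon\|\eta\|^2+2\pi\int\mu^2(\ell-1)|a|^2\,dp.
\end{equation}

Next we decouple $\eta$ from $a$. Impose the $m$ conditions $\int a=0$. Then
\[
K_\kappa\cE a=\int_{X_\infty}\bigl(K_\kappa(\cdot,q)-K_\kappa(\cdot,0)\bigr)\cE a(q)\,dq.
\]
By \eqref{K2}, the right side is an operator applied to $\mu a$ whose Hilbert--Schmidt norm is bounded uniformly in $\kappa$. Also $K_\kappa$ tends in norm to the compact operator $K_0$. Hence for small $\kappa$ there is a subspace $\cL'\subset\cL$, of codimension bounded independently of $\kappa$, on which
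\[
\int a=0,\qquad\|K_\kappa\cE a\|\le\epsilon\|a\|_*,\qquad\|K_\kappa\eta\|\le\epsilon\|\eta\|.
\]
Since $|\nu|\le2$, on $\cL'$ the terms of $\nu K_\kappa[\xi]$ that contain $\eta$ are at most $4\epsilon\|\eta\|^2+2\|a\|_*^2$ in modulus. Together with \eqref{diag} and Lemma \ref{exch}, this gives on $\cL'$
\[
-A(\kappa)[\xi]\ge2\pi\int\mu^2\tau|a|^2\,dp-2|g|\int|a-\av a|\,|\Omega\Theta|\,dp,\qquad\tau=\ell-C_1,
\]
where $C_1>0$ is independent of $\mu_0$ and $\kappa$. We now fix $\mu_0$ so small that $\tau_0=\log(\Lambda/\mu_0)-C_1\ge1$.

On each circle $\av{|a|^2}=|\av a|^2+\av{|a-\av a|^2}$. We complete the square in $a-\av a$ and use \eqref{Om}. Since $d\tau=-r\,dr/\mu^2$ and $\partial_\tau\Theta=-2\pi\mu^2\av a$, the result is
\begin{equation}\label{model}
-A(\kappa)[\xi]\ge\int_{\tau_0}^{L-C_1}\Bigl(\tau|\partial_\tau\Theta|^2-\frac{\gamma^2}\tau|\Theta|^2\Bigr)d\tau,
\end{equation}
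and $\Theta$ vanishes at both end points. The equation $(\tau\Theta')'+\gamma^2\Theta/\tau=0$ is the zero energy equation of \eqref{SWmodel} for the function $(\rho\log\rho)^{1/2}\Theta$, where $\rho=e^\tau$.

By Sturm's oscillation theorem, the negative index of the scalar Dirichlet form in \eqref{model} is the number of interior zeros of the solution $\sin(\gamma\log(\tau/\tau_0))$. This number is at most $\frac\gamma\pi\log L$. As $\Theta$ has $m$ components, a subspace of $\cL'$ on which $A(\kappa)$ is positive definite has dimension at most $\frac{m\gamma}\pi\log L$. Lemma \ref{sign} completes the proof.
\end{proof}

\section{The Asymptotic Behavior of $E_n$ as $n\to\infty$}\label{sAs}

The goal of this section is the following

\begin{prop}\label{exist}
Let $\gamma$ and $d$ be given by \eqref{gd}. There is $\theta\in\R$ such that for every large $n$ the operator $H$ has an eigenvalue $\tilde E_n$, of multiplicity at least $m$, equal to the right side of \eqref{law}. In case {\rm(R)} it has eigenfunctions of angular momenta $1$ and $-1$.
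\end{prop}

Let us first deduce Theorems \ref{T1}, \ref{T2} and \ref{T3}. The sequence $\tilde E_n$ is strictly increasing for $n\ge n_0$. Proposition \ref{upper} with $\kappa^2=|\tilde E_n|/2$ shows that at most $mn+C$ eigenvalues lie below $\tilde E_n/2$, and Proposition \ref{exist} accounts for $m(n-n_0+1)$ of them. Letting $n\to\infty$, we see that only finitely many eigenvalues, counted with multiplicity, are not accounted for. So for large $n$ the multiplicity of $\tilde E_n$ is exactly $m$, and $E_n=\tilde E_{n+j}$ for a fixed integer $j$. Replacing $\theta$ by $\theta+\pi j/\gamma$ gives the theorems.

\subsection{The Set Up of the Zero Energy Problem}
We write $t=\log(\Lambda/|p|)$ and $t'=\log(\Lambda/|q|)$, so that $dq/|q|^2$ is the product of $dt'$ and the angular measure. Let $T\ge1$ be large. Let $\cX_e$ be the real Hilbert space of the real elements of $\cX$ that are even in $p$. Let $\cB$ be the space of even measurable functions $F:\R^2\to\R^m$ that vanish for $t\le T$ and have finite norm $\|F\|_\cB=\sup t|F|$.

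To a triple $(F,\phi,\eta)\in\cB\times\R^m\times\cX_e$ we associate
\begin{equation}\label{chi}
\begin{split}
\xi&=\frac{\cE F}{|p|^2}+\eta,\\
\chi&=\nu\int\bigl(K_0(\cdot,q)-K_0(\cdot,0)\bigr)\cE F(q)\frac{dq}{|q|^2}+2\pi\nu K_0(\cdot,0)\cE\phi+\nu K_0\eta.
\end{split}
\end{equation}
Thus $\chi$ is a regularization of $\nu K_0\xi$, in which $2\pi\phi$ replaces the possibly divergent integral of $F/|q|^2$. By \eqref{K2}, the first term of $\chi$ pairs $F$ with a Bochner integrable function of $q$, so it is a norm limit of finite rank maps. With Lemma \ref{Kest} we conclude that
\begin{equation}\label{cpt}
(F,\phi,\eta)\longmapsto\chi\in\cX_e\quad\text{is a compact map.}
\end{equation}
By Lemma \ref{Mexp}, the function
\[
B(p)=M(|p|)^{-1}+\frac{\cE\cE^*}{2\pi|p|^2t}\,1_{t>T}
\]
is bounded. The zero energy equation $M(|p|)\xi+\chi=0$ holds if
\begin{gather}
2\pi tF=\cE^*\chi\quad\text{for }t>T,\label{eqa}\\
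\eta+B\chi=0.\label{eqb}
\end{gather}

We now rewrite \eqref{eqa} as a perturbed system of ordinary differential equations. Let
\begin{equation}\label{smallk}
\sk(p,q)=\sK_0(p,q)-\sK_0(p,0)1_{t'>t}-\sK_0(0,q)1_{t'<t},\qquad
\cC F=\frac\nu{2\pi}\int\sk(\cdot,q)F(q)\frac{dq}{|q|^2},
\end{equation}
for $t>T$. By \eqref{K1} and symmetry, $|\sk|\le Ce^{-|t-t'|}$. Since $t/t'\le1+|t-t'|$, the operator $\cC$ is bounded on $\cB$ uniformly in $T$. For $t>T$ we also set
\begin{gather*}
\tilde\Omega=\frac{s^2}c\sK_0(p,0)-1=\Omega+O(e^{-2t}),\\
\sigma=\frac\nu{2\pi}\cE^*\bigl(K_0\eta(p)-K_0\eta(0)\bigr)=O(e^{-t/2}\|\eta\|),
\end{gather*}
where the estimates come from \eqref{Kapp} and \eqref{K2}. Finally, let
\begin{equation}\label{PG}
\begin{split}
\Phi(t)&=\phi-\int_T^t\av F\,dt',\\
\Gamma(t)&=\Phi(t)+\frac{s^2}{2\pi c}\Bigl(\int_{t'<t}\sK_0(0,q)F(q)\frac{dq}{|q|^2}+\cE^*K_0\eta(0)\Bigr).
\end{split}
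\end{equation}
Inserting \eqref{smallk} in \eqref{chi}, we find that \eqref{eqa} is equivalent to
\begin{equation}\label{sys}
tF=g(\tilde\Omega\Phi+\Gamma)+\cC F+\sigma,\qquad\Phi'=-\av F,\qquad\Gamma'=\av{\tilde\Omega^{\mathsf T}F},
\end{equation}
with the initial values $\Phi(T),\Gamma(T)$ prescribed by \eqref{PG}. These values depend only on $\phi$ and $\eta$.

\begin{lemma}\label{tail}
If $T$ is large enough, then for every $(\phi,\eta)$ equation \eqref{eqa} has a unique solution $F\in\cB$, and it is a bounded linear function of $(\phi,\eta)$. The function $U=\Phi+i\Gamma/\beta$ is bounded, and the limit
\[
\mathbf a=\lim_{t\to\infty}t^{-i\gamma_*}U(t)\in\C^m
\]
exists. We call $\mathbf a$ the amplitude of the solution.
\end{lemma}

\begin{proof}
Replace $\cC F+\sigma$ in \eqref{sys} by a given $f\in\cB$, and substitute the first equation into the other two. By \eqref{Om} we get a real linear system of the form
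\[
U'=\frac{i\gamma_*}tU+O(e^{-2t}|U|)+O(t^{-2}\|f\|_\cB).
\]
Gronwall's inequality for $t^{-i\gamma_*}U$ shows that this function converges, and that
\[
\sup|U|+\|F\|_\cB\le C\bigl(|U(T)|+T^{-1}\|f\|_\cB\bigr),
\]
with $C$ independent of $T$. So for large $T$ the affine map that sends $F_1\in\cB$ to the solution $F$ with $f=\cC F_1+\sigma$ is a contraction. Its fixed point is the required solution.
\end{proof}

We fix such a $T$. The next result is proved in Appendix \ref{appA}. It requires no assumption on three-body states at the threshold.

\begin{prop}\label{zero}
The system \eqref{eqa}, \eqref{eqb} has a solution with $\mathbf a\ne0$ for which $\Phi=\Phi_1\mathbf e_1$ and $\Gamma=\Gamma_1\mathbf e_1$. In case {\rm(R)} it can be chosen to contain only the angular momenta $\pm1$.
\end{prop}

\subsection{The Zeros of the Zero Energy Solution}
From now on $(F,\phi,\eta)$ is the solution given by Proposition \ref{zero}.

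\begin{lemma}\label{zeros}
There is $\theta\in\R$ such that the large zeros of $\Phi_1$, numbered consecutively, are
\[
t_n=e^{\pi n/\gamma+\theta}+d+O(e^{-\pi n/\gamma}).
\]
\end{lemma}

\begin{proof}
Let $u_0=\mathbf e_1$ and $u_1=\beta^{-1}\Omega\mathbf e_1$. These functions on the circle are orthonormal for the product $\av{f_1\cdot f_2}$. For large $t$ define the Pr\"ufer angle $\vartheta$ and the function $w$ by
\[
\Phi_1+i\Gamma_1/\beta=|U|e^{i\vartheta},\qquad w=|U|\,(u_1\cos\vartheta+u_0\sin\vartheta).
\]
Then $g(\Omega\Phi+\Gamma)=\gamma_*w$, and \eqref{sys} gives
\begin{equation}\label{F0}
F=\frac{\gamma_*}tw+O(t^{-2}),\qquad\partial_t(w/t)=O(t^{-2}).
\end{equation}

Define $\sk^\circ$ as in \eqref{smallk}, with $\sK^\circ$ in place of $\sK_0$. It is homogeneous of degree zero and is $O(e^{-|t-t'|})$. So
\[
\sC f(p)=\frac1{2\pi}\int_{\R^2}\sk^\circ(p,q)f(q/|q|)\frac{dq}{|q|^2}
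\]
defines a symmetric operator on functions on the circle. By \eqref{Kapp},
\[
|\sk-\sk^\circ|\le C\min\bigl(e^{-|t-t'|},\,e^{-2t}+e^{-2t'}\bigr),
\]
and the integral of the right side in $t'$ is $O(e^{-t/2})$. By \eqref{F0} and the exponential decay of $\sk^\circ$ we therefore have $\cC F=\nu\gamma_*t^{-1}\sC w+O(t^{-2})$. Returning to \eqref{sys}, we obtain
\[
F=\frac{\gamma_*}tw+\frac{\nu\gamma_*}{t^2}\sC w+O(t^{-3}).
\]
The last two equations in \eqref{sys} give $|U|^2\vartheta'=\av{w\cdot F}+O(e^{-2t})$. With $C_{ij}=\nu\av{u_i\cdot\sC u_j}$ this becomes
\begin{equation}\label{pruf}
\vartheta'=\frac{\gamma_*}t+\frac{\gamma_*}{t^2}\Bigl(\frac{C_{00}+C_{11}}2+\frac{C_{11}-C_{00}}2\cos2\vartheta+C_{01}\sin2\vartheta\Bigr)+O(t^{-3}).
\end{equation}
We show in Appendix \ref{appB} that
\begin{equation}\label{Cij}
C_{00}=\nu I_1,\qquad C_{11}=\nu I_*,\qquad C_{01}=-\gamma_*/2.
\end{equation}

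By \eqref{pruf}, $\vartheta$ is eventually strictly monotone, and $\vartheta=\gamma_*\log t+\vartheta_\infty+O(1/t)$ for some constant $\vartheta_\infty$. The zeros $t_n$ are the points where $e^{2i\vartheta}=-1$. For $t\ge t_n$ we thus have $e^{2i\vartheta(t)}=-(t/t_n)^{2i\gamma_*}+O(1/t_n)$, and so
\[
t_n\int_{t_n}^\infty e^{2i\vartheta}\,\frac{dt}{t^2}=-\frac{1+2i\gamma_*}{1+4\gamma^2}+O(1/t_n).
\]
By \eqref{gd} and \eqref{Cij},
\[
\frac{C_{00}+C_{11}}2-\frac{\frac12(C_{11}-C_{00})+2\gamma_*C_{01}}{1+4\gamma^2}=d.
\]
Integrating $\vartheta'-\gamma_*/t$ over $(t_n,\infty)$ therefore yields
\[
\frac{\vartheta(t_n)-\vartheta_\infty}{\gamma_*}=\log t_n-\frac d{t_n}+O(t_n^{-2})=\log(t_n-d)+O(t_n^{-2}).
\]
The left side increases by exactly $\pi/\gamma$ from one zero to the next. This proves the lemma.
\end{proof}

\subsection{The Proof of Proposition \ref{exist}}
For small $\kappa>0$ we set
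\[
\xi_\kappa=\frac{\cE F}{\mu^2}+\eta\in\cX,\qquad\Psi_\kappa=\fn\,\Pi Gv\xi_\kappa.
\]
Then $\Psi_\kappa$ is in the domain of $H$, and by \eqref{Pi}
\begin{equation}\label{qm}
(H+\kappa^2)\Psi_\kappa=\fn\,\Pi vJA(\kappa)\xi_\kappa.
\end{equation}

\emph{The choice of $\kappa$.} Extend $\Phi$ by $\phi$ for $t<T$. Since $|p|^2/\mu^2=(1+e^{2(t-L)})^{-1}$ and $\av F=-\Phi'$, an integration by parts gives
\begin{equation}\label{quant}
\phi-\frac1{2\pi}\int\frac F{\mu^2}\,dp=\Xi(L)\mathbf e_1,\qquad\Xi(L)=\int_\R\frac{\Phi_1(t)\,dt}{2\cosh^2(t-L)}.
\end{equation}
By \eqref{F0} and the boundedness of $\Phi_1$, we have for all $t\in\R$
\[
\Phi_1(t)=-\frac{g\Gamma_1(t_n)}{t_n}(t-t_n)+O\bigl(t_n^{-2}(1+|t-t_n|)^2\bigr).
\]
Here $|g\Gamma_1(t_n)|\to\gamma|\mathbf a|>0$. Consequently
\[
\Xi(L)=-\frac{g\Gamma_1(t_n)}{t_n}(L-t_n)+O(t_n^{-2})\quad\text{for }|L-t_n|\le1,
\]
and $\Xi$ has a zero $L_n=t_n+O(1/t_n)$. In the rest of the proof $L=L_n$ and $\kappa=\Lambda e^{-L_n}$.

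\emph{The error.} For $t\ge1$ we have $L\le t(1+|t-L|)$, so $|F|\le CL^{-1}(1+|\log(|p|/\kappa)|)$. Rescaling $p$ by $\kappa$, we get
\begin{equation}\label{scal}
\|\xi_\kappa\|\le\frac C{\kappa L},\qquad
\Bigl\|F\log\frac{\mu^2}{|p|^2}\Bigr\|_{L^2}\le\frac{C\kappa}L,\qquad
\int\frac{\kappa^2|F|}{|p|\,\mu^2}\,dp\le\frac{C\kappa}L.
\end{equation}
Since $M(|p|)\xi+\chi=0$, we can write
\begin{multline*}
A(\kappa)\xi_\kappa=\Bigl(\frac{M(\mu)}{\mu^2}-\frac{M(|p|)}{|p|^2}\Bigr)\cE F+\bigl(M(\mu)-M(|p|)\bigr)\eta\\
+\nu(K_\kappa-K_0)\xi_\kappa+(\nu K_0\xi_\kappa-\chi).
\end{multline*}
For the first term, \eqref{Mdiff} and $M(0)\cE=0$ give
\[
\Bigl(\frac{M(\mu)}{\mu^2}-\frac{M(|p|)}{|p|^2}\Bigr)\cE=\int\frac{Z(k)^*Z(k)\cE}{|k|^2}\Bigl(\frac1{|k|^2+|p|^2}-\frac1{|k|^2+\mu^2}\Bigr)dk=O\Bigl(\log\frac{\mu^2}{|p|^2}\Bigr).
\]
So that term has norm $O(\kappa/L)$ by \eqref{scal}. The second has norm $O(\kappa^2L)$ by \eqref{Z} and \eqref{Mdiff}. The third has norm $O(\kappa/L)$ by Lemma \ref{Kest} and \eqref{scal}. In the fourth, the coefficient of $K_0(\cdot,0)\cE$ vanishes by \eqref{quant} and the choice of $L$, which leaves
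\[
\nu K_0\xi_\kappa-\chi=-\nu\int\bigl(K_0(\cdot,q)-K_0(\cdot,0)\bigr)\frac{\kappa^2\,\cE F(q)}{|q|^2\mu(q)^2}\,dq.
\]
As $F$ is even, we may symmetrize the kernel in $q$. Then \eqref{K3} and \eqref{scal} bound this term by $C\kappa/L$. In view of \eqref{qm}, we have shown that
\begin{equation}\label{err}
\|(H+\kappa^2)\Psi_\kappa\|\le C\kappa/L.
\end{equation}

\emph{The norm.} By \eqref{Pi},
\[
\fn^{-1}\|\Psi_\kappa\|^2=\iint\frac{|Z(k)\xi_\kappa(p)|^2}{(|k|^2+\mu^2)^2}\,dk\,dp+\nu\,(Gv\xi_\kappa,SGv\xi_\kappa).
\]
The last form has the kernel $s^2K_\kappa(p,q)/(D+s^2\kappa^2)=O(\varrho^{-2})$. So it is $O(\kappa^{-2}L^{-2})$, by \eqref{schur} and \eqref{scal}. The double integral with $\eta$ in place of $\xi_\kappa$ is $O(L)$, by \eqref{Z}. On the annulus $\kappa<|p|<2\kappa$, \eqref{ZE} and \eqref{F0} give
\[
\int\frac{|Z(k)\cE F|^2}{(|k|^2+\mu^2)^2}\,dk\ge(2\pi L-C)|F|^2,\qquad\av{|F|^2}=\frac{\gamma^2|\mathbf a|^2+o(1)}{L^2}.
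\]
We multiply by $\mu^{-4}$ and integrate over the annulus. It follows that $\|\Psi_\kappa\|^2\ge C^{-1}\kappa^{-2}L^{-1}$ for large $n$.

\emph{Conclusion.} By \eqref{err} and the spectral theorem, the spectrum of $H$ contains a point
\[
\tilde E_n=-\Lambda^2e^{-2L_n}\bigl(1+O(L_n^{-1/2})\bigr).
\]
It is an eigenvalue by Proposition \ref{upper}, and it has the form \eqref{law} by Lemma \ref{zeros}. In case (R) the function $\Psi_\kappa$ lies in the sum of the angular momentum sectors $\pm1$, and we apply the spectral theorem in this invariant subspace. A reflection of the plane commutes with $H$ and exchanges the two sectors, so $\tilde E_n$ occurs in both. This proves Proposition \ref{exist}, and with it Theorems \ref{T1}, \ref{T2} and \ref{T3}. \qed

\appendix

\section{The Proof of Proposition \ref{zero}}\label{appA}

We combine an index count with Green's formula, an argument familiar from manifolds with cylindrical ends \cite{Me}. Given $(\phi,\eta)$, let $F$ be as in Lemma \ref{tail} and let $\xi,\chi$ be given by \eqref{chi}. Set
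\[
\cT(\phi,\eta)=\eta+B\chi=\xi+M(|p|)^{-1}\chi,
\]
where the second equality follows from \eqref{eqa}. By \eqref{cpt}, $\cT:\R^m\times\cX_e\to\cX_e$ is a Fredholm operator of index $m$. Its kernel is the space of solutions of \eqref{eqa}, \eqref{eqb}.

\begin{lemma}\label{green}
If $(\phi^\sharp,\eta^\sharp)\in\ker\cT$ has amplitude zero, then the corresponding $\chi^\sharp$ is orthogonal to the range of $\cT$.
\end{lemma}

\begin{proof}
Take any $(\phi,\eta)$. For $R>T$ let $\xi_R=1_{t<R}\,\xi\in\cX_e$. By \eqref{chi} and \eqref{PG},
\[
\chi=\nu K_0\xi_R+2\pi\nu K_0(\cdot,0)\cE\Phi(R)+\nu r_R,
\]
where
\[
r_R=\int_{t'>R}\bigl(K_0(\cdot,q)-K_0(\cdot,0)\bigr)\cE F(q)\frac{dq}{|q|^2}+K_0(1_{t>R}\,\eta).
\]
We have $\|1_{t>R}\,\eta\|_{L^1}=O(e^{-R})$. So \eqref{K1} and \eqref{K2} give $\|r_R\|_{L^2}=O(e^{-R/2})$, and $\|r_R(p)\|=O(e^{t-R})$ for $T<t<R$. Hence
\[
|(\xi_R^\sharp,r_R)|\le Ce^{-R/2}+C\int_T^Re^{t-R}\,\frac{dt}t\longrightarrow0\quad\text{as }R\to\infty.
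\]
By \eqref{PG} we also have
\[
\bigl(\xi_R^\sharp,K_0(\cdot,0)\cE\Phi(R)\bigr)=\Phi(R)\cdot\cE^*K_0\xi_R^\sharp(0)=\frac{2\pi c}{s^2}\,\Phi(R)\cdot\bigl(\Gamma^\sharp(R)-\Phi^\sharp(R)\bigr)+o(1).
\]
This tends to zero, because $\Phi,\Gamma$ are bounded and $\Phi^\sharp,\Gamma^\sharp\to0$. Both limits remain zero when the roles of the two triples are exchanged. Since $K_0$ is symmetric, it follows that $(\xi_R^\sharp,\chi)-(\chi^\sharp,\xi_R)\to0$. But $\xi^\sharp=-M(|p|)^{-1}\chi^\sharp$, so this difference equals $-(\chi^\sharp,1_{t<R}\,\cT(\phi,\eta))$.
\end{proof}

Suppose that every element of $\ker\cT$ had amplitude zero. The map $(\phi,\eta)\mapsto\chi$ would be injective on $\ker\cT$. Indeed, $\chi=0$ forces $F=0$ and $\eta=0$, and then $\phi=\lim\Phi(t)=0$. By Lemma \ref{green} the cokernel of $\cT$ would have dimension at least $\dim\ker\cT$. This is impossible, since the index is $m>0$. So there is a solution with $\mathbf a\ne0$, which settles case (A).

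In case (R) the group $O(2)$ acts simultaneously on $x$ and $p$, and in the standard way on $\R^m=\R^2$. All our constructions commute with this action. Decompose the finite dimensional real representation $\ker\cT$ into irreducible ones, and choose one on which the amplitude does not vanish. The amplitude embeds it in $\C^2=\R^2\oplus i\R^2$, so it is the standard representation, whose angular momenta are $\pm1$. It contains a non-zero element fixed by the reflection in the first axis. For this element $\mathbf a\ne0$, and $\Phi$ and $\Gamma$ are multiples of $\mathbf e_1$. \qed

\section{The Proof of \eqref{Cij}}\label{appB}

Identify $\R^2$ with $\C$, and write $p=|p|e^{i\alpha}$ and $q=pe^{\tau+i\psi}$. Then $D=2|p||q|(\cosh\tau+c\cos\psi)$. Let
\[
h_j(\tau)=\frac1{2\pi}\int_0^{2\pi}\frac{\cos j\psi\,d\psi}{2(\cosh\tau+c\cos\psi)}.
\]
These functions satisfy
\begin{equation}\label{rec}
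2h_j\cosh\tau+c\,(h_{j-1}+h_{j+1})=\delta_{j0}.
\end{equation}
For $|z|<1$ we have $\int_\R\frac{d\tau}{2(\cosh\tau+z)}=\frac{\arccos z}{\sqrt{1-z^2}}$, and the odd part of this function is $-\sum_{l\ge0}\frac{4^l(l!)^2}{(2l+1)!}z^{2l+1}$. The mean of $\cos^{2l+1}\psi\,\cos((2j+1)\psi)$ is $2^{-2l-1}\binom{2l+1}{l-j}$. With the notation \eqref{Is} we therefore have
\[
\int_\R h_1\,d\tau=-\sum_{l\ge0}\frac{c^{2l+1}}{2(l+1)}=I_1,\qquad
\int_\R h_3\,d\tau=-\sum_{l\ge0}\frac{l\,c^{2l+1}}{2(l+1)(l+2)}=I_3.
\]

Assume first that $m=2$. In the basis $\mathbf e_\pm=(1,\pm i)/\sqrt2$, the first row of $\sK^\circ$ is
\[
\sK^\circ_{++}=\frac{\overline{(q+cp)}\,(p+cq)}{s^2D}=\frac c{s^2}+\frac{p\bar q}D,\qquad
\sK^\circ_{+-}=\frac{\overline{(q+cp)(p+cq)}}{s^2D}.
\]
So $\sk^\circ_{++}=p\bar q/D$, and the diagonal element of $\sC$ on $e^{ij\alpha}\mathbf e_+$ is $\int h_{j-1}\,d\tau$. This vector has angular momentum $j+1$. The operator $\sC$ is real and preserves angular momentum. Let
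\[
w_j=\sqrt2\,\re(e^{ij\alpha}\mathbf e_+)=(\cos j\alpha,-\sin j\alpha).
\]
Then
\[
\av{w_0\cdot\sC w_0}=\av{w_2\cdot\sC w_2}=I_1,\qquad\av{w_{-2}\cdot\sC w_{-2}}=I_3,
\]
and $w_2$ is not coupled to $w_0$ or to $w_{-2}$.

The element $\av{w_0\cdot\sC w_{-2}}$ is the real part of the element of $\sC$ between $\mathbf e_+$ and $e^{2i\alpha}\mathbf e_-$. By the formula for $\sK^\circ_{+-}$, it equals
\[
\frac1{s^2}\int_\R\Bigl(ce^\tau h_0+(1+c^2)h_1+ce^{-\tau}h_2-c\,1_{\tau>0}\Bigr)d\tau.
\]
By \eqref{rec}, the even part of the integrand is $\frac12\bigl((2-c^2)h_1-c^2h_3\bigr)$. Hence
\[
\av{w_0\cdot\sC w_{-2}}=\frac{(2-c^2)I_1-c^2I_3}{2s^2}=-\frac c{2s^2}.
\]
For $m=2$ we have $u_0=w_0$ and $u_1=w_{-2}$. For $m=1$ the operator $\sC$ is the compression of the one above to the first coordinate, and $u_0=w_0$, $u_1=(w_{-2}+w_2)/\sqrt2$. In both cases we obtain \eqref{Cij}. \qed

\end{document}
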